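\documentclass[a4paper,12pt,twoside]{amsart}
\usepackage{amsthm,amssymb,amsmath,url}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\def\cP{{\mathcal P}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cF{{\mathcal F}}
\def\cU{{\mathcal U}}
\def\cA{{\mathcal A}}
\def\fo{{\mathfrak o}}
\def\fm{{\mathfrak m}}
\def\fn{{\mathfrak n}}
\def\fp{{\mathfrak p}}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\def\rd{{\rm rd}}
\def\ug{{\rm ug}}
\def\Prob{{\rm Prob}}

\subjclass[2020]{19K56, 20G15, 20E42, 22D25}
\begin{document}
\title{$K$-theory and the growth of unipotent subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a finitely generated linear group over an arbitrary field. We prove that $\Gamma$ has the rapid decay property if and only if its unipotent subgroups grow at a uniformly polynomial rate in the word metric of $\Gamma$. We then prove the Baum-Connes conjecture for $\Gamma$ whenever this rate is subexponential. This covers all torsion-free linear groups in positive characteristic and all countable subgroups of compact Lie groups.
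\end{abstract}
\maketitle

\section{Introduction}
Let $\Gamma$ be a finitely generated subgroup of $\GL(n,K)$, where $K$ is any field. Familiar examples are the lattices in real and $p$-adic groups, but no discreteness is assumed here. We estimate the norm of the reduced $C^*$-algebra $C^*_r(\Gamma)$, and prove that unipotent subgroups are the only obstruction to rapid decay.

To be precise, let $\ell$ be a word length on $\Gamma$, with balls $B(r)$, and write $\|f\|$ for the norm in $C^*_r(\Gamma)$. Set
\[
\rd(r)=\sup_f \frac{\|f\|^2}{\|f\|_2^2},\qquad \ug(r)=\sup_U |U\cap B(r)|.
\]
Here $f$ runs over the nonzero elements of $\C\Gamma$ supported in $B(r)$, and $U$ over the subgroups of $\Gamma$ which consist of unipotent matrices. The group has \emph{rapid decay} if $\rd$ is bounded by a polynomial \cite{Ha},\cite{J}. We call $\ug$ the \emph{unipotent growth} of $\Gamma$.

\begin{thm}\label{main}
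For every finitely generated linear group $\Gamma$ there is a constant $C$ such that
\[
\ug(r)\le \rd(r)\le r^C\,\ug(Cr),\qquad r\ge2.
\]
In particular, $\Gamma$ has rapid decay if and only if its unipotent growth is polynomial.
\end{thm}

The lower bound is the classical obstruction coming from amenable subgroups. For general finitely generated groups it is not the only one, by an example of Sapir \cite{Sa}. The upper bound contains Valette's conjecture on cocompact lattices \cite{V} as a special case; see \S8.

For a reductive $p$-adic group, $K$-theory can be approached through the tempered dual, as in the computation of Kamran and Plymen \cite{KP} for the spherical $C^*$-algebra. Its countable subgroups have, as a rule, no tractable dual. They do act on the affine building, and we use such actions to prove Theorem \ref{main} and then the following result.

\begin{thm}\label{BC}
Let $\Gamma$ be a countable subgroup of $\GL(n,K)$ whose finitely generated subgroups have subexponential unipotent growth. Then the Baum-Connes assembly map $K_j^{top}(\Gamma)\to K_j\,C^*_r(\Gamma)$ is an isomorphism for $j=0,1$.
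\end{thm}

The hypothesis holds trivially if $1$ is the only unipotent element of $\Gamma$. It follows that \emph{the Kadison-Kaplansky conjecture is true for all linear groups in positive characteristic}. Theorem \ref{BC} does not apply to $\SL(n,\Z)$ with $n\ge3$, whose unipotent growth is exponential.

The idea is to view $f$ as a sum over paths in $\Gamma$. We repeatedly replace an operator $T$ by a well-chosen part of $T^*T$ or $TT^*$, losing a polynomial factor each time. After a bounded number of steps the surviving paths have a common centre, and a Hilbert-Schmidt estimate sees only the stabilizer of this centre. The use of $T^*T$ and the Hilbert-Schmidt norm goes back to Ramagge, Robertson and Steger \cite{RRS}, and the use of centres to Haagerup \cite{Ha}; see also \cite{Sa}. The new point is that the centre is selected by the operator, so that triangles need not have centres of their own.

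\section{The doubling of paths}
In \S\S2--5, $\Gamma$ is any countable group with a length function $\ell$. Fix $r\ge2$ and $f\in\C\Gamma$ supported in $B(r)$. Replacing $f(\gamma)$ by $|f(\gamma)|+|f(\gamma^{-1})|$ does not decrease $\|f\|$, and at most doubles $\|f\|_2$. So we may assume that $f$ is nonnegative and symmetric, with $\|f\|=1$. The matrix
\[
T(x,y)=f(x^{-1}y)
\]
is then a self-adjoint operator of norm $1$ on $\ell^2(\Gamma)$. The letter $C$ denotes constants which may change from line to line, but never depend on $r$ or $f$.

A \emph{path} of length $m\ge1$ is a sequence $p=(x_0,\dots,x_m)$ in $\Gamma$ whose weight
\[
{\rm wt}(p)=T(x_0,x_1)\cdots T(x_{m-1},x_m)
\]
is positive. We write $x\in p$ if $x$ is a vertex of $p$. The group acts freely on paths by left translation, and preserves weights.

Let $\cP$ be a set of paths of length $m$. Let $T_\cP(x,y)$ be the total weight of the paths in $\cP$ from $x$ to $y$, and put $\|\cP\|=\|T_\cP\|$. We have $0\le T_\cP\le T^m$ entrywise. We call $\cP$ \emph{large} if it is finite, $m\le C$ and $\|\cP\|\ge r^{-C}$.

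For $\cI,\cJ\subset\cP$, let $\cI^*$ be the set of reversed paths, and $\cI\cJ$ the set of all concatenations which are defined. Then $T_{\cI^*}=T_\cI^*$ and $T_{\cI\cJ}=T_\cI T_\cJ$. The two sets $\cI^*\cJ$ and $\cI\cJ^*$ are the \emph{doubles} of $(\cI,\cJ)$. A path in a double has one parent in $\cI$ and one in $\cJ$, and its vertex set is the union of theirs.

The next lemma is a relative of the Cotlar-Stein lemma, applied level by level as in the Rademacher-Menshov argument.

\begin{lem}\label{double}
Let $\cP$ be finite, and let $\Pi_0=\{\cP\},\Pi_1,\dots,\Pi_D$ be partitions of $\cP$, each refining the one before. There is a pair $(\cI,\cJ)$ with a double $\cP'$ satisfying
\[
\|\cP'\|\ge \|\cP\|^2/(8D+1),
\]
such that one of the following holds:
\begin{enumerate}
\item[(a)] $\cI=\cJ$ is a block of $\Pi_D$;
\item[(b)] for some $k<D$, the sets $\cI$ and $\cJ$ are disjoint, each is a union of blocks of $\Pi_{k+1}$, and $\cI\cup\cJ$ is a block of $\Pi_k$.
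\end{enumerate}
\end{lem}

\begin{proof}
Let $\theta$ be the largest norm of a double of such a pair. A block $\cI$ of $\Pi_D$ has $\|\cI\|^2=\|\cI^*\cI\|\le\theta$. Suppose that a block of $\Pi_k$ splits into blocks of $\Pi_{k+1}$ with operators $T_1,\dots,T_N$. By descending induction on $k$, it is enough to prove
\begin{equation}\label{CS}
\Big\|\sum T_i\Big\|^2\le\max\|T_i\|^2+8\theta.
\end{equation}
Let $I$ be a uniformly random subset of $\{1,\dots,N\}$, with complement $J$, and put $T_I=\sum_{i\in I}T_i$. The mean of $4T_I^*T_J$ is $\sum_{i\ne j}T_i^*T_j$. Hence
\[
\Big\|\sum T_i\Big\|^2\le\Big\|\sum T_i^*T_i\Big\|+4\theta=\big\|(T_iT_j^*)_{i,j}\big\|+4\theta.
\]
The diagonal part of this block matrix has norm $\max\|T_i\|^2$. The off-diagonal part is four times the mean of the corner $(T_iT_j^*)_{i\in I,j\in J}$.

Given vectors $\xi_j,\zeta_i$, define $\xi=(\sum|\xi_j|^2)^{1/2}$ and $\zeta=(\sum|\zeta_i|^2)^{1/2}$ pointwise. All our matrices have nonnegative entries, so
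\[
\Big|\sum_{i\in I,\,j\in J}\langle T_iT_j^*\xi_j,\zeta_i\rangle\Big|\le\langle T_IT_J^*\xi,\zeta\rangle\le\theta\|\xi\|\,\|\zeta\|.
\]
Each corner therefore has norm at most $\theta$, and (\ref{CS}) follows.
\end{proof}

\begin{lem}\label{count}
Let $\cP$ be a set of paths of length $m$ and let $U$ be a subgroup of $\Gamma$. Suppose that the intersection of $\cP$ with any $\Gamma$-orbit is covered by $L$ orbits of $U$, and that each conjugate of $U$ has at most $M$ elements in $B(2mr)$. Then
\[
\|\cP\|^2\le LM\|f\|_2^2.
\]
\end{lem}

\begin{proof}
Enlarging $\cP$ does not decrease its norm, so we may assume that $\cP=U\cP$. Let $Y$ be a set of representatives for $U\backslash\Gamma$. For $x,y\in Y$, the block of $T_\cP$ indexed by $Ux\times Uy$ is a convolution operator on $U$, of norm at most $\sum_{u\in U}T_\cP(x,uy)$. This sum has at most $M$ nonzero terms, for if $u_0$ and $u$ index two of them, then
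\[
(x^{-1}u_0y)^{-1}(x^{-1}uy)\in y^{-1}Uy\cap B(2mr).
\]
The norm of a block matrix is at most the $\ell^2$-norm of the norms of its blocks. By Cauchy-Schwarz,
\[
\|\cP\|^2\le M\sum_{x\in Y,\,y\in\Gamma}T_\cP(x,y)^2\le M\sum_{p\in U\backslash\cP}{\rm wt}(p)\,T^m(x_0,x_m),
\]
where $p=(x_0,\dots,x_m)$. Each $\Gamma$-orbit contains exactly one path with $x_0=1$. So the last sum is at most
\[
L\sum_y T^m(1,y)^2=L\|T^m\delta_1\|^2\le L\|T\delta_1\|^2=L\|f\|_2^2.\qedhere
\]
\end{proof}

\section{The cone of positive definite matrices}
Let $P$ be the convex cone of positive definite real $n\times n$ matrices. It is a symmetric space, on which $\GL(n,\R)$ acts linearly by $g\cdot Q=gQg^t$. We write $Q\sim_cQ'$ if $c^{-1}Q\le Q'\le cQ$. This relation is invariant, and $d(Q,Q')\le R$ implies $Q\sim_{e^R}Q'$.

Let $\Gamma$ act on $P$ through a homomorphism to $\GL(n,\R)$, and put $Q_x=x\cdot 1$. Let $H(p)\subset P$ be the convex hull, in the linear sense, of $\{Q_x:x\in p\}$.

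The next lemma is an operator-norm analogue of the first selection lemma of B\'ar\'any \cite{Ba}; compare also \cite{FG}.

\begin{lem}\label{arch}
Let $\cP$ be large, and suppose that $d(1,Q_x)\le Cr$ for all vertices $x$ of its paths. After a bounded number of doublings we obtain a large set $\cP'$ and a point $Q\in P$ such that, for every $p\in\cP'$, we have $Q\sim_2Q'$ for some $Q'\in H(p)$.
\end{lem}

\begin{proof}
Round the entries of each $Q_x$ to multiples of $e^{-Cr}/2n$. This gives matrices $\tilde Q_x\sim_2Q_x$, which take at most $e^{C'r}$ values for some constant $C'$. We shall give each path $p$ a \emph{label} in the convex hull of $\{\tilde Q_x:x\in p\}$. At first, the label is $\tilde Q_{x_0}$.

Regard labels as vectors with $n(n+1)/2$ coordinates. Suppose that all labels agree in the first $j-1$ coordinates, and that the logarithm of their number is $O(r)$. List the values of the $j$th coordinate in increasing order, and bisect the list repeatedly until only single values remain. This gives a chain of partitions with $D=O(r)$, and Lemma \ref{double} gives a large double of a pair $(\cI,\cJ)$.

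In either case of that lemma, some number $t$ weakly separates the $j$th coordinates on $\cI$ from those on $\cJ$. For each label from $\cI$ and each label from $\cJ$, choose a point with $j$th coordinate $t$ on the segment between them. Use it to label all paths whose parents have these two labels. The new labels agree in the first $j$ coordinates, and their number has at most been squared.

After $n(n+1)/2$ steps all labels are equal, and we let $Q$ be their common value.
\end{proof}

\begin{lem}\label{hull}
Let $p$ be a path of length $m\le C$, with $d(1,Q_x)\le Cr$ for $x\in p$. There is a list of at most $r^C$ matrices such that each $Q\in H(p)$ satisfies $Q\sim_4Q'$ for some $Q'$ in the list.
\end{lem}

\begin{proof}
Write $Q=\sum t_jQ_{x_j}$ as a convex combination, and put $\epsilon=e^{-2Cr}/(m+1)$, so that $\epsilon\sum Q_{x_j}\le Q$. Let $t_j'$ be the least integral power of $2$ with $t_j'\ge\max(t_j,\epsilon)$. Then $Q\le\sum t_j'Q_{x_j}\le4Q$, and each $t_j'$ takes $O(r)$ values.
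\end{proof}

\section{The convex functions on an affine building}
A building has no linear coordinates. In their place we use the slopes of certain convex functions, which take only finitely many values.

For buildings we follow \cite[Ch.~11]{AB}. Let $X$ be an affine building of dimension $\kappa$, with its complete CAT(0) metric $d$. It may be reducible, and it need not be locally finite. Its model apartment is a Euclidean space $\mathbb A$, which we identify with its dual. The affine Weyl group is $W_a=\Lambda\rtimes W$, where $\Lambda$ is the coroot lattice. A \emph{chart} is a type-preserving isometry from $\mathbb A$ onto an apartment. The images of $0$ under charts are the vertices of type $0$.

Let $\omega_1,\dots,\omega_\kappa$ be the fundamental weights, and let $\eta=\sum\omega_i$. These linear forms are integral on $\Lambda$. For $x,z\in X$, let $\vec d(x,z)$ be the dominant $W$-conjugate of $z-x$, computed in any chart containing both points. For a dominant weight $\omega$ put
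\[
\delta_\omega(x,z)=\omega(\vec d(x,z))=\max_{w\in W}\,(w\omega)(z-x).
\]
Then $\delta:=\delta_\eta=\sum\delta_{\omega_i}$ lies between two positive multiples of $d$.

Fix an apartment, and let $\rho_a$ be the retraction onto it centred at one of its alcoves $a$. For $z$ in this apartment and any $x\in X$ we have
\begin{equation}\label{retr}
\delta_\omega(x,z)=\max_a\,\max_{w\in W}\,(w\omega)(z-\rho_ax).
\end{equation}
Indeed, $\rho_a$ folds $[x,z]$ into a polygonal line, so that $z-\rho_ax$ is a convex combination of $W$-conjugates of $\vec d(x,z)$. This gives the inequality $\ge$. Equality is attained when $a$ contains $z$.

By (\ref{retr}), each function $\delta_\omega(x,\cdot)$ is convex. Let $\cF$ be the set of functions $h:X\to[0,\infty)$ which in every chart have the form
\[
h=\max_{w\in W}\,(w\eta+k_w),\qquad k_w\in\Z.
\]
These functions are convex and Lipschitz, and $\cF$ is closed under finite maxima. If $x$ has type $0$, then $\rho_ax\in\Lambda$ and so $\delta(x,\cdot)\in\cF$.

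The \emph{slope} of $h\in\cF$ at a point $o$ is
\[
\sup_{z\ne o}\frac{\max(0,h(o)-h(z))}{d(o,z)}.
\]
In a chart containing $o$, let $E\subset W\eta$ be the set of gradients of the terms which attain the maximum at $o$. Let $g_E$ be the point of the convex hull of $E$ nearest to $0$. The supremum over this apartment is $|g_E|$. If $g_E\ne0$, it is attained in the direction $-g_E$ and in no other. Thus all slopes belong to the \emph{finite} set
\[
\Sigma=\{|g_E|:\emptyset\ne E\subset W\eta\},
\]
and positive slopes are attained. The slope is $0$ exactly when $o$ minimizes $h$.

Fix $o\in X$, $t\ge0$ and $s\in\Sigma$ with $s>0$. Let $\cF(o,s,t)$ be the set of $h\in\cF$ with $h(o)=t$ and slope at most $s$ at $o$. Such a function satisfies $h\ge t-s\,d(o,\cdot)$, and we put
\[
I(h)=\{z\in X:h(z)=t-s\,d(o,z)\}.
\]
The set $\cF(o,s,t)$ is closed under finite maxima, and
\begin{equation}\label{meet}
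I(\max(h,h'))=I(h)\cap I(h').
\end{equation}

\begin{lem}\label{seg}
For $h\in\cF(o,s,t)$, the set $I(h)$ is a geodesic segment $[o,o']$, possibly a point, and the slope of $h$ at $o'$ is less than $s$. As $h$ varies in $\cF(o,s,t)$, the length of $I(h)$ takes at most $C(t+1)$ values.
\end{lem}

\begin{proof}
The set $I(h)$ is closed and lies within distance $t/s$ of $o$. By convexity it contains $[o,z]$ whenever it contains $z$. Suppose that it contained two points at the same distance $\lambda$ from $o$. Their midpoint would be strictly closer to $o$, and $h$ would be at most $t-s\lambda$ there, which is impossible. So $I(h)$ is a segment $[o,o']$.

For all $z$ we have
\[
h(z)\ge t-s\,d(o,z)\ge h(o')-s\,d(o',z).
\]
Equality throughout, with $z\ne o'$, would give a point of $I(h)$ further from $o$ than $o'$. Since positive slopes are attained, the slope at $o'$ is less than $s$.

Let $\lambda=d(o,o')>0$. Take a chart which contains $o'$ and which extends fixed coordinates on a fixed alcove containing $o$. Then $o'=o+\lambda v$, where $v$ is one of the finitely many vectors $-g_E/|g_E|$. For $\mu\ge0$, the piecewise affine function $h(o+\mu v)$ equals $t-s\mu$ exactly when $\mu\le\lambda$. So there is $w$ with $(w\eta)(v)>-s$ and
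\[
t-s\lambda=(w\eta)(o)+k_w+\lambda\,(w\eta)(v).
\]
For given $v$ and $w$, this confines $\lambda$ to an arithmetic progression with difference at least $1/(2|\eta|)$. Since $\lambda\le t/s$, the last assertion follows.
\end{proof}

Now let $\Gamma$ act on $X$ by type-preserving automorphisms, and fix a vertex $b_0$ of type $0$. To a path $p$ we attach the function
\[
h_p=\max_{x\in p}\,\delta(xb_0,\cdot)\in\cF.
\]
The function attached to a path in a double is the maximum of those attached to its parents.

\begin{lem}\label{nonarch}
Let $\cP$ be large, and suppose that $d(b_0,xb_0)\le Cr$ for all vertices $x$ of its paths. After a bounded number of doublings we obtain a large set $\cP'$ and a point $b\in X$ which minimizes $h_p$ for every $p\in\cP'$.
\end{lem}

\begin{proof}
The numbers $h_p(b_0)$ are integers of size $O(r)$. By the triangle inequality for the operator norm, we may pass to a large subset on which they are equal. So all $h_p$ lie in one set $\cF(o,s,t)$ with $t\le Cr$, where at first $o=b_0$ and $s=\max\Sigma$. We show that, if $s>0$, one doubling reproduces this situation with a smaller $s\in\Sigma$. After at most $|\Sigma|$ doublings all slopes at the current point are $0$, and we take this point for $b$.

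Let $0=\lambda_0<\dots<\lambda_D$ include all the lengths in Lemma \ref{seg}, with $D=O(r)$. Let $I_k(p)$ be the part of $I(h_p)$ within distance $\lambda_k$ of $o$, and let $\Pi_k$ be the partition of $\cP$ according to the set $I_k(p)$. Lemma \ref{double} gives a large double of a pair $(\cI,\cJ)$.

We claim that $I(h_p)\cap I(h_q)$ is the same segment $[o,o']$ for all $p\in\cI$ and $q\in\cJ$. This is clear in case (a). In case (b) we have $I_{k+1}(p)\ne I_{k+1}(q)$, so the intersection is shorter than $\lambda_{k+1}$. By (\ref{meet}) its length is one of the $\lambda_j$, hence at most $\lambda_k$. It therefore equals $I_k(p)=I_k(q)$, which depends only on the block of $\Pi_k$.

By (\ref{meet}) and Lemma \ref{seg}, all the new functions take the value $t-s\,d(o,o')\le t$ at $o'$, and have slope less than $s$ there.
\end{proof}

\begin{lem}\label{min}
Let $\mu$ be the minimum of $h_p$, and let $M$ be the set where it is attained. Each $\Gamma$-orbit in $X$ meets $M$ in at most $C(\mu+1)^\kappa$ points.
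\end{lem}

\begin{proof}
The set $M$ is convex. There is $x\in p$ such that $\delta(xb_0,\cdot)=\mu$ on all of $M$. Otherwise we could choose, for each $x\in p$, a point $z_x\in M$ with $\delta(xb_0,z_x)<\mu$. By convexity, taking successive midpoints with all the $z_x$ would produce a point where $h_p<\mu$.

Put $y=xb_0$. We claim that $\vec d(y,\cdot)$ is injective on $M$. Let $z,z'\in M$ with $\vec d(y,z)=\vec d(y,z')$. On $[z,z']$ the convex functions $\delta_{\omega_i}(y,\cdot)$ have constant sum, so each is affine. Each takes the same value at both ends, so each is constant. Then $d(y,\cdot)$ is constant on $[z,z']$. In a CAT(0) space this forces $z=z'$.

As $y$ has type $0$, the map $\vec d(y,\cdot)$ sends a $\Gamma$-orbit into a single $W_a$-orbit in $\mathbb A$. The latter is a union of at most $|W|$ cosets of $\Lambda$, and the image of $M$ lies in a ball of radius $C\mu$.
\end{proof}

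When $X$ is a tree, $h_p$ is an increasing affine function of the distance to the circumcentre of $\{xb_0:x\in p\}$. There is only one positive slope, and one doubling gives all the paths the same circumcentre.

\section{The Haagerup inequality}
Let $\Gamma$ act on $P$ and on $X$ as above. Let $z_0=(1,b_0)\in P\times X$, and suppose that $d(z_0,\gamma z_0)\le C\ell(\gamma)$ for all $\gamma$. For $(Q,b)\in P\times X$ put
\[
\Gamma(Q,b)=\{\gamma\in\Gamma:\ \gamma b=b,\ \ \gamma\cdot Q\sim_{64}Q\}.
\]

\begin{thm}\label{general}
Let $\cU$ be a family of subgroups of $\Gamma$ which is closed under conjugation. Suppose that there is $N$ such that every set $\Gamma(Q,b)$ is covered by $N$ cosets $U\gamma$ of some $U\in\cU$. Then
\[
\rd(r)\le r^C\sup_{U\in\cU}|U\cap B(Cr)|,\qquad r\ge2.
\]
\end{thm}

\begin{proof}
We first localize. Affine buildings and homogeneous Hadamard manifolds have finite Nagata dimension, and so have their products \cite[\S\S2--3]{LS}. This means that there are constants $c,k$ such that, for every $\lambda>0$, the space $P\times X$ has a covering $(V_i)$ by sets of diameter at most $c\lambda$, where no set of diameter at most $\lambda$ meets more than $k$ of the $V_i$.

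Take $\lambda=O(r)$ so that $d(z_0,\gamma z_0)\le\lambda/2$ on $B(r)$. Let $S_i$ be the set of $x\in\Gamma$ such that the closed ball of radius $\lambda/2$ about $xz_0$ meets $V_i$. Each $x$ lies in at most $k$ of the $S_i$, and each path of length $1$ lies in some $S_i$. For nonnegative $\xi\in\ell^2(\Gamma)$ we obtain
\[
\langle T\xi,\xi\rangle\le\sum_i\langle T1_{S_i}\xi,1_{S_i}\xi\rangle\le k\,\sup_i\|1_{S_i}T1_{S_i}\|\,\|\xi\|^2.
\]
Hence some $S_i$ has a finite subset $S$ with $\|1_ST1_S\|\ge1/2k$. After a left translation we have $1\in S$, so that $d(z_0,xz_0)\le Cr$ for $x\in S$. The paths of length $1$ in $S$ form a large set.

Apply Lemma \ref{arch} and then Lemma \ref{nonarch}. All vertices remain in $S$. The conclusion of Lemma \ref{arch} survives further doublings, since these only enlarge $H(p)$. We obtain a large set $\cP$ of paths of length $m$, and a point $(Q,b)$, for which the conclusions of both lemmas hold. Let $U\in\cU$ be the subgroup attached to $(Q,b)$.

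Let $p$ be a path of length $m$ starting at $1$, and consider the elements $\gamma$ with $\gamma p\in\cP$. The point $\gamma^{-1}b$ minimizes $h_p$, and $\min h_p\le h_p(b_0)\le Cr$. By Lemma \ref{min}, $\gamma^{-1}b$ takes at most $r^C$ values. Also $\gamma^{-1}\cdot Q\sim_8Q'$ for one of the $r^C$ matrices $Q'$ of Lemma \ref{hull}. So these elements $\gamma$ fall into $r^C$ classes, in such a way that $\gamma\gamma'^{-1}\in\Gamma(Q,b)$ whenever $\gamma,\gamma'$ are in the same class. Each class is covered by $N$ cosets of $U$.

Thus Lemma \ref{count} applies with $L=Nr^C$, and gives
\[
r^{-C}\le\|\cP\|^2\le Nr^C\,\|f\|_2^2\,\sup_{U\in\cU}|U\cap B(2mr)|.
\]
Since $\|f\|=1$ and $m\le C$, the theorem is proved.
\end{proof}

\section{The unipotent subgroups}
Let $\Gamma\subset\GL(n,K)$ be finitely generated. We may assume that $K$ is a finite extension of a field $K_0$ of rational functions in variables $t=(t_1,\dots,t_e)$, $e\ge1$, over the prime field. Regard $K^n$ as a vector space over $K_0$, and add the inverse of the determinant as a further diagonal entry. Neither step changes the set of unipotent elements. With a new value of $n$, we then have
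\begin{equation}\label{ring}
\Gamma\subset\SL(n,A),\qquad A=\fo[t][1/g],
\end{equation}
where $\fo$ is $\Z$ or $\F_p$, and $0\ne g\in\fo[t]$.

Let $V$ be the finite set of discrete valuations of $K_0$ consisting of $-\deg$ and the valuations attached to the prime factors of $g$ in $\fo[t]$. For an integer $R\ge0$ put
\[
A_R=\{a\in A:v(a)\ge-R\text{ for all }v\in V\}.
\]
Then $g^RA_R$ consists of polynomials over $\fo$ of degree at most $R+R\deg g$. So $A_R$ is a finitely generated $\fo$-module, and $A_0=\fo$. This use of valuations is due to Alperin and Shalen \cite{AS}; see also \cite{GHW}, and \cite{D} for groups without unipotents.

\begin{proof}[Proof of Theorem \ref{main}]
A unipotent group $U$ is nilpotent, hence amenable. So the indicator function $f$ of $U\cap B(r)$ has $\|f\|=\|f\|_1=\|f\|_2^2$. This gives the lower bound.

For the upper bound, let $X$ be the product over $v\in V$ of the buildings of $\SL(n)$ over the completions of $K_0$. The action of $\Gamma$ preserves types. The stabilizer $\Gamma_b$ of a point fixes a vertex in each factor, and so preserves a lattice for each $v$. Hence the characteristic polynomials of its elements have coefficients in $A_0=\fo$. We verify the hypothesis of Theorem \ref{general} for the family of all unipotent subgroups.

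Suppose that $\fo=\F_p$, and let $\Gamma$ act trivially on $P$, so that $\Gamma(Q,b)=\Gamma_b$. All eigenvalues of elements of $\Gamma_b$ lie in the field with $q=p^{n!}$ elements. Consider a composition factor of $\overline{K_0}^{\,n}$ for $\Gamma_b$, of dimension $n_i$. By Burnside's theorem the image of $\Gamma_b$ contains a basis of its endomorphism algebra. An element of the image is determined by the traces of its products with this basis, so the image has at most $q^{n_i^2}$ elements. The subgroup acting trivially on all composition factors is unipotent, and has index at most $q^{n^2}$ in $\Gamma_b$.

Suppose that $\fo=\Z$. Embed $A$ in $\R$, and let $\Gamma$ act on $P$ accordingly. Given $(Q,b)$, conjugate in $\GL(n,\R)$ so that $Q=1$. The elements of $\Gamma(Q,b)$ then lie in the compact set of matrices with $\|\gamma^{\pm1}\|\le8$. Divide this set into $N=N(n)$ pieces of diameter less than $1/(8n)$. If $\gamma,\gamma'\in\Gamma(Q,b)$ lie in the same piece, then $\gamma\gamma'^{-1}$ belongs to
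\[
E=\{\gamma\in\Gamma_b:\|\gamma-1\|<1/n\}.
\]
For $j\ge1$ and $\gamma_1,\dots,\gamma_j\in E$, the trace of $(\gamma_1-1)\cdots(\gamma_j-1)$ is an integer of absolute value less than $1$, hence $0$. These products span a real algebra $\fn$, without unit, on which the trace vanishes. So every element of $\fn$ is nilpotent, and $U=\Gamma\cap(1+\fn)$ is a unipotent subgroup containing $E$. The set $\Gamma(Q,b)$ is covered by $N$ cosets of $U$.
\end{proof}

\section{The Baum-Connes correspondence for linear groups}
The assembly map of a countable linear group is injective, by a theorem of Guentner, Higson and Weinberger \cite{GHW}, who also proved surjectivity for subgroups of $\GL(2,K)$. Lafforgue \cite{L2} proved that it is bijective for reductive groups over local fields, and for their discrete subgroups with rapid decay. Liao \cite{Li} found an obstacle to Lafforgue's method for the lattice ${\rm Sp}(4,\F_q[t])$, whose unipotent growth is exponential. For general discrete groups, counterexamples have been announced \cite{O}.

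A linear group need not be discrete in any finite product of groups over local fields. We shall therefore use infinitely many local fields, and pass to a limit in $K$-theory.

For a local field $F$, let $G=\SL(n,F)$, let $H$ be its upper triangular subgroup, and let $Z(G)$ be the compact convex set of probability measures on $G/H$. Let $\gamma_G\in KK^G(\C,\C)$ be the $\gamma$-element of \cite{K},\cite{KS}. For a finitely generated group $\Gamma$ and $s\ge0$, let $\cA_s$ be the Banach algebra obtained by completing $\C\Gamma$ in the unconditional norm
\[
\|f\|_{\cA_s}=\big\|\,e^{s\ell}|f|\,\big\|.
\]
We need three known results.

\begin{enumerate}
\item[(HT)] If $\Gamma$ acts affinely and amenably on a compact convex metrizable set $Z$, then the composite
\[
K_*^{top}(\Gamma)\to K_*\,C^*_r(\Gamma)\to K_*(C(Z)\rtimes_r\Gamma)
\]
is an isomorphism. This is Higson's argument in \cite[\S3]{Hi}, which rests on Tu's theorem \cite{T}.

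\item[(MN)] The element $\gamma_G$ factors in $KK^G$ through the unit map $\mathbb C\to C(Z(G))$. Indeed, $Z(G)$ is equivariantly contractible for every compact subgroup. By \cite[\S\S4, 8]{MN}, the unit map therefore becomes invertible after tensoring with the source of the Dirac morphism, and $\gamma_G$ factors through this source.

\item[(L)] For every homomorphism $\sigma:\Gamma\to G$ and every $s>0$, the element $\sigma^*\gamma_G$ acts by descent as the identity on the image of $K_*\,\cA_s$ in $K_*\,C^*_r(\Gamma)$. Indeed, by \cite[\S\S2.2, 3]{L2} there is a length $\ell_G$ on $G$ such that $\gamma_G=1$ in $KK^{ban}_{G,\epsilon\ell_G}(\C,\C)$ for all $\epsilon>0$. We pull this equality back along $\sigma$, with $\epsilon\,\ell_G\circ\sigma\le s\ell$, and apply the descent for unconditional completions, which is compatible with Kasparov's \cite[\S1]{L2}.
\end{enumerate}

Let $S\subset G$ be compact. An \emph{$(S,\epsilon)$-mean} is a norm-continuous map $z\mapsto m_z$ from $Z(G)$ to the probability densities in $L^1(G)$, all supported in one compact set, such that
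\[
\|m_{sz}-s\,m_z\|_1\le\epsilon,\qquad s\in S,\ z\in Z(G).
\]
It is enough to define such a map on $G/H$, and then integrate. Means exist for all $(S,\epsilon)$, because $H$ is amenable. For nonarchimedean $F$ we need to bound the support independently of $F$. Given a discrete valuation $v$ and a matrix $g$ of determinant $1$, let $|g|_v\ge0$ be the maximum of $-v$ over the entries of $g$ and $g^{-1}$. This is a length function.

\begin{lem}\label{mean}
Given $\epsilon>0$, there is an integer $N=N(n,\epsilon)$ with the following property. For every nonarchimedean local field $(F,v)$ and every integer $r\ge1$, there is a $(\{|g|_v\le r\},\epsilon)$-mean supported in $\{|g|_v\le Nr\}$.
\end{lem}

\begin{proof}
Let $G_0=\{|g|_v=0\}$, so that $G=G_0H$. Let $M$ be a positive integer, and let $\Delta$ be the set of diagonal elements $a$ with $|a|_v\le Mr$. Let $J$ be the group of upper unitriangular matrices $u$ with $v(u_{ij})\ge-2(M+1)r(j-i)$.

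Let $h=a'u'\in H$, with $a'$ diagonal, $u'$ unitriangular and $|h|_v\le r$. Then $|a'|_v\le r$, and $a^{-1}u'a\in J$ for all $a\in\Delta$. Hence $h\Delta J=a'\Delta J$. Let $\phi$ be the normalized left Haar measure of $H$ on $\Delta J$, pushed forward to $G/G_0$ and viewed as a density on $G$. It is invariant under $H\cap G_0$. Counting lattice points gives $\|h\phi-\phi\|_1\le C_n/M$, with $C_n$ depending only on $n$.

Put $m_{kH}=k\phi$ for $k\in G_0$. This is well defined and locally constant. If $gk=k'h$ with $k'\in G_0$ and $h\in H$, then $|h|_v=|g|_v$ and $\|m_{gkH}-g\,m_{kH}\|_1=\|\phi-h\phi\|_1$. We take $M\ge C_n/\epsilon$ and $N=2n(M+1)$.
\end{proof}

\begin{lem}\label{spec}
Let $A$ be as in (\ref{ring}), let $v\in V$ and let $E\subset A$ be finite. There are a nonarchimedean local field $(F,v_F)$, a ring homomorphism $\sigma:A\to F$ and an integer $\lambda\ge1$ such that $v_F(\sigma a)=\lambda v(a)$ for $a\in E$.
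\end{lem}

\begin{proof}
We may assume that $E$ generates $A$ and that $0\notin E$. Let $v(\pi)=1$, and let $A'$ be the ring generated by $\pi$ and the elements $(a\pi^{-v(a)})^{\pm1}$, $a\in E$. It lies in the valuation ring of $v$, so $\pi$ belongs to a maximal ideal $\fm$ of $A'$. Let $\fp\subset\fm$ be a prime ideal, maximal subject to $\pi\notin\fp$.

Every nonzero prime of $(A'/\fp)_\fm$ contains $\pi$. So this noetherian local domain has only finitely many primes of height one, and hence has dimension one. Since $A'/\fp$ is a finitely generated domain, it too has dimension one, and its fraction field is a global field. Let $F$ be the completion at a place above $\fm$. The map $A\subset A'[1/\pi]\to F$ sends each $a\pi^{-v(a)}$ to a unit, and we take $\lambda=v_F(\pi)$.
\end{proof}

The next lemma is a variant of the exactness theorem of \cite{GHW}, in which only local fields appear.

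\begin{lem}\label{amen}
Let $\Gamma$ be as in (\ref{ring}). There are local fields $F_i$ and homomorphisms $\sigma_i:\Gamma\to G_i=\SL(n,F_i)$, $i\ge1$, such that $\Gamma$ acts amenably on $\prod_iZ(G_i)$.
\end{lem}

\begin{proof}
Let $S$ be a finite symmetric generating set containing $1$, and let $\epsilon>0$. We construct a finite product $Z$ of spaces $Z(G_i)$, and a continuous map $\mu:Z\to\Prob(\Gamma)$ with $\|\mu_{sz}-s\mu_z\|_1\le2\epsilon$ for $s\in S$. The lemma follows by taking all the factors obtained for $\epsilon=1,1/2,1/3,\dots$

We make the following choices, in this order. Let $N=N(n,\epsilon/|V|)$, let $c\ge1$ be an integer bounding $|s|_v$ for $s\in S$ and $v\in V$, and put $R=2Nc$.

If $\fo=\Z$, choose embeddings $\tau_1,\dots,\tau_k:A\to\R$ which together embed $A_R$ as a discrete subgroup of $\R^k$. This is possible because $g^RA_R$ consists of integer polynomials of bounded degree, and the points with algebraically independent coordinates are dense in $\R^e$. For each $j$ choose a $(\tau_jS,\epsilon/k)$-mean, supported in a compact set $\Omega_j$. If $\fo=\F_p$, then $A_R$ is finite and we take $k=0$. In both cases the set
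\[
D=\{\gamma\in\Gamma:\ |\gamma|_v\le R\text{ for all }v\in V,\quad \tau_j\gamma\in\Omega_j\Omega_j^{-1}\text{ for all }j\}
\]
is finite and contains $1$.

For each $v\in V$, apply Lemma \ref{spec} to the entries of the elements of $SD$ and of their inverses. We obtain $\sigma_v$ and $\lambda_v$. Lemma \ref{mean} gives a $(\sigma_vS,\epsilon/|V|)$-mean supported in the ball $\Omega_v$ of radius $N\lambda_vc$. If $\gamma\in SD$ and $\sigma_v\gamma\in\Omega_v\Omega_v^{-1}$, then $|\gamma|_v\le R$.

Let $G$, $Z$, $\Omega$, $m$ be the products of all these groups, spaces, supports and means, and let $\sigma:\Gamma\to G$ be the diagonal map. Then $\|m_{sz}-s\,m_z\|_1\le2\epsilon$ for $s\in S$, and
\begin{equation}\label{barrier}
\gamma\in SD,\quad\sigma\gamma\in\Omega\Omega^{-1}\quad\Longrightarrow\quad\gamma\in D.
\end{equation}

Make $\Gamma$ into a graph with edges $\{\gamma,s\gamma\}$, $s\in S$. For $z\in Z$, $g\in G$ and $t>0$ put
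\[
E(z,g,t)=\{\gamma\in\Gamma:m_{\gamma z}(\gamma g)>t\}.
\]
If this set contains $1$, then $\sigma$ maps it into $\Omega\Omega^{-1}$. By (\ref{barrier}), the connected component $Y$ of $1$ in it is then contained in $D$. Let $\nu(z,g,t)$ be the uniform probability measure on $Y^{-1}$, or $0$ if $1\notin E(z,g,t)$. Define
\[
\mu_z=\int_G\int_0^\infty\nu(z,g,t)\,dt\,dg.
\]
Its total mass is $\int m_z=1$. As $\nu$ is determined by $E\cap D$, we have $\|\mu_z-\mu_{z'}\|_1\le2\sum_{\gamma\in D}\|m_{\gamma z}-m_{\gamma z'}\|_1$, so $\mu$ is continuous.

Finally, $E(sz,sg,t)=E(z,g,t)s^{-1}$. Hence $\nu(sz,sg,t)=s\,\nu(z,g,t)$ unless exactly one of $1$ and $s$ lies in $E(z,g,t)$, in which case the difference has norm $1$. Therefore
\[
\|\mu_{sz}-s\mu_z\|_1\le\int_G|m_{sz}(sg)-m_z(g)|\,dg\le2\epsilon.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{BC}]
The conjecture passes to increasing unions \cite{BMP}, so we may assume that $\Gamma$ is finitely generated. By Theorem \ref{main}, $\rd(r)=e^{o(r)}$.

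We first show that every class in $K_*\,C^*_r(\Gamma)$ comes from some $\cA_s$ with $s>0$. Let $a$ be a matrix over $\C\Gamma$ which is invertible over $C^*_r(\Gamma)$, scaled so that $\|a\|\le1$. Then $b=1-a^*a$ has $\|b\|<1$, and its entries are supported in some $B(r)$. The entries of $b^j$ are supported in $B(jr)$ and have $\ell^2$-norm at most $\|b\|^j$. So their norms in $\cA_s$ are at most
\[
e^{sjr}\,\rd(jr)^{1/2}\,\|b\|^j,
\]
which decays exponentially in $j$ when $s$ is small. Thus the power series for $a^{-1}=(1-b)^{-1}a^*$ and for $a(1-b)^{-1/2}$ converge over $\cA_s$. Now $K_1$ is generated by such matrices $a$, and $K_0$ by the projections $\frac12(1+a(1-b)^{-1/2})$ with $a=a^*$. This proves the claim.

Take $\sigma_i$ and $Z=\prod_i Z(G_i)$ from Lemma \ref{amen}. By the claim and (L), each $\sigma_i^*\gamma_{G_i}$ acts as the identity on $K_*\,C^*_r(\Gamma)$. Suppose that $x\in K_*\,C^*_r(\Gamma)$ maps to $0$ in $K_*(C(Z)\rtimes_r\Gamma)$. By continuity of $K$-theory, it already maps to $0$ for some finite product $Z_k=\prod_{i\le k}Z(G_i)$. By (MN), the product of the elements $\sigma_i^*\gamma_{G_i}$, $i\le k$, factors in $KK^\Gamma$ through $\C\to C(Z_k)$. This product both fixes $x$ and annihilates it, so $x=0$.

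The second map in (HT) is therefore injective. Since the composite is an isomorphism, so is the assembly map.
\end{proof}

\section{Groups with polynomial unipotent growth}
Suppose first that $1$ is the only unipotent element of $\Gamma$. This is so for subgroups of compact Lie groups, and for multiplicative subgroups of finite-dimensional division algebras. It is also so for torsion-free linear groups in characteristic $p$, where a unipotent element has $p$-power order. These groups have rapid decay when finitely generated, and satisfy the Baum-Connes conjecture when countable. For a torsion-free group, surjectivity of the assembly map implies that $0$ and $1$ are the only idempotents in $C^*_r(\Gamma)$; see \cite{V}. This gives the statement on the Kadison-Kaplansky conjecture in \S1.

Unipotent elements are also harmless in the presence of nonpositive curvature.

\begin{thm}\label{cat}
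A linear group which acts properly, cocompactly and isometrically on a proper {\rm CAT(0)} space has rapid decay, and all its subgroups satisfy the Baum-Connes conjecture.
\end{thm}

\begin{proof}
We use the following properties of such an action \cite[II.2.8, II.6.10, II.7]{BH}. Finite subgroups have bounded order. Solvable subgroups are finitely generated and virtually abelian, of rank at most some $k$. Elements of infinite order have translation length at least some $c>0$. A free abelian subgroup acts by translations on a flat whose dimension is its rank.

In characteristic $p$ a unipotent group is locally finite, so $\ug$ is bounded. In characteristic $0$ a unipotent subgroup $U$ is torsion-free nilpotent and virtually abelian, hence free abelian of rank at most $k$. The translation vectors of the elements of $U\cap B(r)$ are $c$-separated and have length $O(r)$. So $\ug(r)=O(r^k)$, and the same bound holds for each finitely generated subgroup. Theorems \ref{main} and \ref{BC} now apply.
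\end{proof}

Theorem \ref{cat} includes the cocompact lattices in semisimple algebraic groups over local fields, which are the subject of Valette's conjecture. Earlier results in higher rank concern products of factors of rank one or of type $A_2$; see \cite{RRS},\cite{L1},\cite{C1}, the survey \cite{C2} and the recent article \cite{BN}.

Linearity plays no part in Theorem \ref{general}. Let $\Gamma$ act by automorphisms on any affine building, with point stabilizers of bounded order. We apply that theorem to the type-preserving subgroup, which has finite index, with $\cU=\{1\}$ and the trivial action on $P$. It shows that $\Gamma$ has rapid decay for the length $d(b_0,\gamma b_0)$. For products of trees this is due to Chatterji and Ruane \cite{CR}. Here the building may be exotic, and it need not be locally finite.

\end{document}
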